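\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator\supp{supp}
\DeclareMathOperator\dv{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\e}{\epsilon}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{H\"older Stability in the Anisotropic Calder\'on Problem for Real-Analytic Riemannian Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, under analytic a priori bounds, a compact Riemannian manifold of dimension $n\geq 3$ depends H\"older continuously, up to a diffeomorphism, on its Dirichlet-to-Neumann map on an arbitrarily small boundary patch. No symmetry, conformal structure or finite-dimensional parametrization is assumed, and the estimate holds on the whole manifold in every $C^k$ norm. It uses only $O(\log(1/\e))$ explicit boundary voltages, where $\e$ is the error in the data. We also show that this number of voltages is optimal, and that H\"older stability fails in every Denjoy-Carleman class with faster than analytic growth. The main tools are: i) a finite family of formal series which play the role of Simon's amplitude function for a general metric, and ii) a closed Riccati system for these series, which turns layer stripping into a Cauchy-Kovalevskaya problem.
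\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{DKN1}, Daud\'e, Kamran and Nicoleau found an infinite-dimensional family of radial potentials on the unit ball for which the inverse Steklov and Calder\'on problems are H\"older stable near the boundary. The family is obtained by adding certain exponential series to Simon's amplitude function \cite{Si}. Their motivation was to improve the logarithmic estimates of \cite{DKN0} for warped product metrics, and they pointed out that more general coefficients might need other methods. Some restriction is unavoidable, since the logarithmic estimate of Alessandrini \cite{Al} cannot be replaced by a H\"older estimate under bounds on finitely many derivatives \cite{Ma,KRS}.

\vskip .1in
\noindent The purpose of this paper is to decide when H\"older stability holds for the recovery of a \emph{general Riemannian metric}. In the scale of Denjoy-Carleman classes, the answer is that it holds exactly under analytic bounds. The positive half of this statement is a quantitative form of the uniqueness theorems of Lee and Uhlmann \cite{LeU} and of Lassas and Uhlmann \cite{LaU}. We now describe the results.

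\vskip .1in
\noindent By an \emph{analytic manifold} $M$ we mean a compact connected domain, with non-empty real-analytic boundary, in a real-analytic manifold $\hat M$ of dimension $n\geq 3$. We write $M^\circ$ for its interior and set $d=n-1$. Fix a finite analytic atlas of $M$, each chart being relatively compact in a larger one. A set $\K$ of metrics on $M$ is \emph{analytically bounded} if there is $K>0$ such that, in these charts,
\begin{equation}\label{class}
|\partial^\alpha g_{ij}|\leq K^{|\alpha|+1}\alpha!\quad\text{for all }\alpha,\qquad (g_{ij})\geq K^{-1}I,\qquad\text{for all } g\in\K .
\end{equation}
The measurements are made on a \emph{patch} $\Gamma\subset\partial M$, by which we mean the ball $\{y\in\R^d:|y|<1\}$ in an analytic chart of $\partial M$ defined near its closure. Every non-empty open subset of $\partial M$ contains a patch.

\vskip .1in
\noindent For $f\in C_c^\infty(\Gamma)$, let $u_g^f$ be the solution of $\Delta_g u=0$ in $M$, $u=f$ on $\partial M$. The local Dirichlet-to-Neumann (DN) map is given by the bilinear form
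\begin{equation}
\langle\Lambda_g f,\omega\rangle=\int_M\langle du_g^f,du_g^\omega\rangle_g\,dV_g,\qquad f,\omega\in C_c^\infty(\Gamma).
\end{equation}
It is unchanged if $g$ is pulled back by a diffeomorphism equal to the identity on $\Gamma$. We write $\|f\|$ for the $H^{1/2}(\R^d)$ norm on $C_c^\infty(\Gamma)$, $\|\cdot\|_*$ for the dual norm, and $\|\cdot\|_\Gamma$ for the corresponding operator norm.

\vskip .1in
\noindent We shall use only the following boundary voltages. Fix $\chi\in C_c^\infty(\Gamma)$ equal to $1$ near $0$. Let $\Xi\subset\R^d$ consist of the $n(n-1)/2$ vectors $e_a$ and $e_a+e_b$, $a<b$, and set
\begin{equation}
f_{\xi,\tau}=\chi\, e^{\tau\varphi_\xi},\qquad \varphi_\xi(y)=i\,\xi\cdot y-\tfrac12\, y\cdot y,\qquad \xi\in\Xi,\quad \tau=1,2,\dots
\end{equation}
Fix also two non-negative, non-zero functions $b_0,b_1\in C_c^\infty(\Gamma\setminus\{0\})$ with disjoint supports, such that $b_1=1$ near some point $y_*$. Let
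\[
\mathcal B=\{b_0,\,b_1,\,y_1b_1,\dots,y_db_1\},\qquad
\mathcal F_N=\mathcal B\cup\{f_{\xi,\tau}:\ \xi\in\Xi,\ 1\leq\tau\leq N\}.
\]
Given metrics $g_1,g_2$ on two manifolds whose boundaries both contain $\Gamma$, we put
\begin{equation}\label{defdelta}
\e_N=\max_{f\in\mathcal F_N}\|(\Lambda_{g_1}-\Lambda_{g_2})f\|_*,\qquad \delta=\e_N+e^{-N}.
\end{equation}
Our main result is the following.

\begin{thm}\label{Main}
Let $M_1,M_2$ be analytic manifolds of dimension $n\geq3$ with a common patch $\Gamma$, and let $\K_j$ be an analytically bounded set of metrics on $M_j$. There are $\theta\in(0,1)$, $\delta_0>0$ and constants $C_k$ with the following property. If $g_1\in\K_1$, $g_2\in\K_2$ and $N\geq1$ are such that $\delta\leq\delta_0$, then there is a smooth diffeomorphism $\Phi:M_1\to M_2$, equal to the identity on $\Gamma$, such that
\begin{equation}\label{mainest}
\|\Phi^*g_2-g_1\|_{C^k(M_1)}\leq C_k\,\delta^\theta\qquad\text{for all }k\geq0 .
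\end{equation}
If $M_1=M_2$, with the same patch, then $\Phi$ is the identity on the whole component of the boundary which contains $\Gamma$.
\end{thm}

\begin{coro}\label{Coro}
In the same setting, there are $\theta\in(0,1)$, $\e_0>0$ and constants $C_k$ such that, whenever $\|\Lambda_{g_1}-\Lambda_{g_2}\|_\Gamma\leq\e_0$, there is a diffeomorphism $\Phi$ as above with
\[
\|\Phi^*g_2-g_1\|_{C^k(M_1)}\leq C_k\,\|\Lambda_{g_1}-\Lambda_{g_2}\|_\Gamma^{\theta}\qquad\text{for all }k\geq0 .
\]
\end{coro}

\noindent The two manifolds are not assumed to be diffeomorphic, and the estimate holds up to the inaccessible part of the boundary. Through the correspondence $\gamma=\sqrt{\det g}\,g^{-1}$, it applies to analytic anisotropic conductivities. For rotation invariant metrics on the ball which induce the round metric on the sphere, the right-hand side is controlled by $\sup_l|\sigma_l(g_1)-\sigma_l(g_2)|$, where $\sigma_l$ is the Steklov eigenvalue on spherical harmonics of degree $l$. This is the quantity used in \cite{DKN1}.

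\vskip .1in
\noindent Theorem \ref{Main} is sharp in several respects, even with measurements on the whole boundary. Let $\B$ be the closed unit ball of $\R^n$ and $g_e$ the Euclidean metric. For $0<\rho\leq1$, let $\mathcal A_\rho$ be the set of metrics which extend holomorphically to the $\rho$-neighbourhood of $\B$ in $\C^n$, with $|g-g_e|\leq 1/2$ there in matrix norm. Set
\[
\mathbf d(g_1,g_2)=\inf\big\{\|\Phi^*g_2-g_1\|_{C^0(\B)}:\ \Phi\text{ is a diffeomorphism of }\B,\ \Phi|_{\partial\B}=\id\big\}.
\]
We call a class of metrics on $\B$ \emph{$\theta$-stable} if $\mathbf d(g_1,g_2)\leq C\|\Lambda_{g_1}-\Lambda_{g_2}\|^\theta_{H^{1/2}\to H^{-1/2}}$ in this class whenever the right-hand side is small enough. Here $\Lambda_g$ is the full DN map. By Corollary \ref{Coro}, each $\mathcal A_\rho$ is $\theta$-stable for some $\theta>0$.

\begin{thm}\label{Sharp}
Let $n\geq3$.
\begin{itemize}
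\item[i)] If $\mathcal A_\rho$ is $\theta$-stable, then $\theta\leq C\sqrt\rho$, where $C$ depends only on $n$.
\item[ii)] Let $L_k>0$ satisfy $L_k^{1/k}\to\infty$. The class of metrics $g\geq g_e/2$ such that $|\partial^\alpha(g-g_e)|\leq \alpha!\,L_{|\alpha|}$ on $\B$ for all $\alpha$ is not $\theta$-stable for any $\theta>0$.
\item[iii)] For all $\rho$ and $\theta>0$ there are $c,\e_0>0$ with the following property. If $0<\e\leq\e_0$, $m\leq c\log(1/\e)$, and $f_1,\dots,f_m$ are any real unit vectors of $H^{1/2}(\partial\B)$, then there are $g_1,g_2\in\mathcal A_\rho$ with
\[
\max_i\|(\Lambda_{g_1}-\Lambda_{g_2})f_i\|_{H^{-1/2}}\leq\e,\qquad \mathbf d(g_1,g_2)\geq\e^\theta .
\]
\end{itemize}
\end{thm}

\noindent Part ii) covers the non-analytic Gevrey classes, and also the quasianalytic classes of \cite{CJLT}. Part iii) and Theorem \ref{Main} show that the number of voltages needed for H\"older accuracy is of the exact order $\log(1/\e)$.

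\vskip .1in
\noindent Let us compare these statements with earlier work. Uniqueness for analytic coefficients goes back to Kohn and Vogelius \cite{KV} in the isotropic case, and to \cite{LeU,LaU,LTU} for metrics; see also \cite{LLS}. It was extended to quasianalytic metrics in \cite{CJLT}, and uniqueness for smooth metrics has recently been announced in \cite{OA}. These are qualitative theorems. On the quantitative side, Kang and Yun \cite{KY} proved H\"older estimates for each derivative of the metric at the boundary, with an exponent depending on the order of the derivative. In the interior, there are estimates of log-log type for a conformal factor on an admissible manifold \cite{CS}, and of logarithmic type on Painlev\'e-Liouville manifolds \cite{DKN2}. Lipschitz or H\"older estimates are known for finite-dimensional families, also with finitely many measurements \cite{AV,AS,Ca}. We know of no earlier H\"older estimate in the interior for general analytic metrics.

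\vskip .1in
\noindent The proof draws on several known ideas. Analytic symbols and the analytic WKB method are due to Boutet de Monvel and Kr\'ee \cite{BK} and Sj\"ostrand \cite{Sj}. They were applied to the linearized Calder\'on problem for a potential in \cite{SU,BLU}, and our Gaussian quasimodes are of the kind used in \cite{BLU}. Riccati equations underlie \cite{LeU}, \cite{Si} and the layer stripping method \cite{SCII}. Scales of Banach spaces \cite{Ni} were used for hyperbolic inverse problems by Romanov \cite{Ro}. Splitting the inverse problem into an unstable linear step and a stable nonlinear step follows the radial theory of \cite{Si,DKN1,DMMN}. Finally, we continue isometries as in Myers \cite{My} and identify points by harmonic functions as in \cite{LaU,LLS}. The main new point is that the $n(n-1)/2$ series attached to the directions $\xi\in\Xi$ satisfy a \emph{closed} first order system in a scale of Banach algebras. This controls all the Taylor coefficients of the metric with a single H\"older exponent.

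\begin{rem}
The constants in Theorem \ref{Main} come partly from compactness, and we give no explicit value of $\theta$. Also, Theorem \ref{Main} does not contain the theorem of \cite{DKN1}, which concerns potentials and allows an $L^2$ radial background.
\end{rem}

\section{Notation and set-up of the model}\label{setup}

Throughout, $C,c,\theta$ denote positive constants which depend only on the a priori data and may change from line to line. We write $\D_\rho$ for the polydisc of radius $\rho$ centered at $0$ in $\C^n$ or $\C^d$.

\subsection{Two facts about analytic functions}

\begin{lemma}\label{twoconst}
Let $\Omega\subset\C^k$ be open and connected, $\Omega'\Subset\Omega$, and let $E\Subset\Omega\cap\R^k$ be a real ball. There are $C,\theta>0$ such that every holomorphic $w$ with $|w|\leq1$ on $\Omega$ satisfies
$\sup_{\Omega'}|w|\leq C\|w\|_{H^{-1}(E)}^\theta$.
\end{lemma}

\begin{proof}
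Cauchy's inequalities bound $w$ in every $H^s(E)$, so Sobolev interpolation gives the estimate on a smaller real cube. The two-constants theorem, applied to one variable at a time, extends it to a small polydisc. The three circles theorem, along finitely many chains of balls, extends it to $\Omega'$.
\end{proof}

\noindent Let $\K$ be analytically bounded. Its elements extend holomorphically, with uniform bounds, to a fixed complex neighbourhood of $M$. Its closure in $C^0$ is compact and satisfies (\ref{class}). By Lemma \ref{twoconst}, $C^0$ convergence in $\K$ implies uniform convergence on a smaller complex neighbourhood.

\vskip .1in
\noindent The second fact is the theorem of Morrey and Nirenberg \cite{MN} on analyticity in the interior and at the boundary for the Dirichlet problem. Its estimates depend only on the ellipticity constant, the analytic bounds of the coefficients and the $L^2$ norm of the solution. We use it in the following form.

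\begin{lemma}\label{MNlemma}
Let $f\in C_c^\infty(\Gamma)$ and $x\in M\setminus\supp f$. The functions $u_g^f$, $g\in\K$, extend holomorphically, with a uniform bound, to a complex neighbourhood of $x$ which is independent of $g$.
\end{lemma}

\noindent The map $g\mapsto u_g^f$ is continuous from $C^0$ to $H^1$. Hence these extensions depend continuously on $g$, uniformly on a smaller neighbourhood.

\subsection{The amplitudes of a metric}

We say that a smooth metric $g$ satisfies $H(\rho,K)$ if the following two conditions hold.
\begin{itemize}
\item[(a)] $\|\Lambda_g\|_\Gamma\leq K$.
\item[(b)] The boundary normal coordinates $(t,y)$ are defined on $[0,\rho)\times(-\rho,\rho)^d$, and there
\[
g=dt^2+h_{ab}(t,y)\,dy^ady^b,
\]
where $h$ extends holomorphically to $\D_\rho$ with $|h|,|h^{-1}|\leq K$.
\end{itemize}
The normal coordinates are obtained by solving the geodesic equation. Therefore all the metrics of an analytically bounded set satisfy $H(\rho,K)$ with the same constants. We take $\rho$ so small that $\chi=1$ on $(-\rho,\rho)^d\subset\Gamma$. Set
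\begin{equation}\label{muG}
\mu=\sqrt{\det h},\qquad G=\mu^2h^{-1},\qquad\text{so that}\qquad \det G=\mu^{2(n-2)} .
\end{equation}
With $\nabla$ and $\dv$ acting in $y$, we have
\begin{equation}\label{lapl}
\mu\,\Delta_gu=\partial_t(\mu\,\partial_tu)+\dv(\mu^{-1}G\nabla u),\qquad \Lambda_gf=-\mu\,\partial_tu_g^f\big|_{t=0}.
\end{equation}
The next lemma is the analytic WKB construction. We include its proof in order to check that the constants are uniform.

\begin{lemma}\label{WKB}
Assume $H(\rho,K)$ and let $\xi\in\Xi$. There are holomorphic functions $\psi,a_0,a_1,\dots$ on a polydisc $\D_{\rho_1}$ such that, with $Ta=2\langle d\psi,da\rangle_g+(\Delta_g\psi)a$,
\begin{gather}
\langle d\psi,d\psi\rangle_g=0,\qquad Ta_0=0,\qquad Ta_j=-\Delta_ga_{j-1}\quad(j\geq1),\label{transport}\\
\psi(0,y)=\varphi_\xi(y),\qquad a_0(0,y)=1,\qquad a_j(0,y)=0\quad(j\geq1).\nonumber
\end{gather}
Moreover $|\psi|\leq C$ and $|a_j|\leq C^{j+1}j!$ on $\D_{\rho_1}$, and $\mathrm{Re}\,\psi\leq-ct-|y|^2/2$ at real points with $t\geq0$. The constants $\rho_1,C,c$ depend only on $n,\rho,K$.
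\end{lemma}

\begin{proof}
We solve $\partial_t\psi=-(-h^{ab}\partial_a\psi\,\partial_b\psi)^{1/2}$ by the Cauchy-Kovalevskaya theorem. At the origin the radicand is $h^{ab}\xi_a\xi_b\geq c$. So $\psi$ exists and is bounded on a uniform polydisc, on which $\mathrm{Re}\,\partial_t\psi\leq-c$. This gives the bound on $\mathrm{Re}\,\psi$.

The holomorphic vector field $2\langle d\psi,d\,\cdot\,\rangle_g$ is uniformly transversal to $\{t=0\}$. Choose coordinates $(s,z)$ in which it is $\partial_s$, with $s=0$ and $z=y$ on $\{t=0\}$. Then $a_0$ is the exponential of a bounded function. Writing $a_j=a_0\tilde a_j$, we must solve
\[
\partial_s\tilde a_{j+1}=L\tilde a_j,\qquad \tilde a_{j+1}|_{s=0}=0,\qquad \tilde a_0=1 .
\]
Here $L=-a_0^{-1}\Delta_g\,a_0$ is a second order operator with bounded holomorphic coefficients on the set where $\varrho:=\rho_2-|s|-\max_a|z_a|>0$, for some uniform $\rho_2\leq1$.

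Suppose that $|\tilde a_j|\leq C_1^jj!\,\varrho^{-j}$. Cauchy's inequalities on polydiscs of radius $\varrho/(2j+4)$ give $|L\tilde a_j|\leq C_2(j+2)^2C_1^jj!\,\varrho^{-j-2}$, with $C_2$ independent of $j$ and $C_1$. The integral of $\varrho^{-j-2}$ along the segment $[0,s]$ is at most $\varrho^{-j-1}/(j+1)$. Hence $|\tilde a_{j+1}|\leq4C_2C_1^j(j+1)!\,\varrho^{-j-1}$, and the induction closes with $C_1=4C_2$.
\end{proof}

\noindent Let $\hbar$ be a formal variable, which stands for $1/\tau$, and let $a=\sum_ja_j\hbar^j$. We define the \emph{amplitudes} of $g$ in the direction $\xi$ as the formal series
\begin{equation}\label{defPV}
P=\sum_{j\geq0}P_j\hbar^j=\mu\Big(\partial_t\psi+\hbar\,\frac{\partial_ta}{a}\Big),\qquad
V=\sum_{j\geq0}V_j\hbar^j=\nabla\psi+\hbar\,\frac{\nabla a}{a}.
\end{equation}
On the boundary $a=1$, so that
\begin{equation}\label{PVbdry}
V|_{t=0}=\nabla\varphi_\xi,\qquad P_0|_{t=0}=\mu\,\partial_t\psi,\qquad P_{j+1}|_{t=0}=\mu\,\partial_ta_j .
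\end{equation}
The series $P|_{t=0}$ is the analogue of the high energy expansion of the Weyl-Titchmarsh function. Its Borel transform in $\hbar$ is the analogue of Simon's amplitude.

\subsection{A Riccati system in a scale of Banach algebras}

For $u=e^{\psi/\hbar}a$ we have $\mu\,\partial_tu=\hbar^{-1}Pu$ and $\nabla u=\hbar^{-1}Vu$, and (\ref{transport}) says that $\Delta_gu=0$ formally. We insert these relations in (\ref{lapl}) and divide by $\hbar^{-1}u$. This gives
\[
\partial_tP+\dv(\mu^{-1}GV)+\hbar^{-1}\mu^{-1}\big(P^2+G(V,V)\big)=0 .
\]
Let $Sw=(w-w|_{\hbar=0})/\hbar$. Separating the coefficient of $\hbar^{-1}$, and differentiating (\ref{defPV}), we obtain
\begin{gather}
G(V_0,V_0)=-P_0^2,\label{eik}\\
\partial_tP=-\dv(\mu^{-1}GV)-\mu^{-1}S\big(P^2+G(V,V)\big),\qquad \partial_tV=\nabla(\mu^{-1}P).\label{ricc}
\end{gather}
For $r>0$, let $X_r$ be the space of formal series $w=\sum w_{\alpha,j}\,y^\alpha\hbar^j$ with
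\[
\|w\|_r=\sum_{\alpha,j}|w_{\alpha,j}|\,\frac{r^{|\alpha|+j}}{j!}<\infty .
\]
Since $i!\,j!\leq(i+j)!$, this is a commutative Banach algebra. Since $m\,r'^{\,m-1}\leq r^m/(r-r')$ for $0<r'<r$, we have
\begin{equation}\label{scale}
\|\partial_{y_a}w\|_{r'}\leq\frac{\|w\|_r}{r-r'},\qquad \|Sw\|_{r'}\leq\frac{\|w\|_r}{r-r'} .
\end{equation}
Thus, on this scale, division by $\hbar$ costs no more than one derivative.

\vskip .1in
\noindent Let $w=\sum w_j(t,y)\hbar^j$, where the $w_j$ are holomorphic on a fixed polydisc and $|w_j|\leq C^{j+1}j!$. By Cauchy's inequalities, for small $r$ and $|t|$, the map $t\mapsto w(t)\in X_r$ is holomorphic and
\begin{equation}\label{nearconst}
\|w(t)-w_0(0,0)\|_r\leq C(r+|t|).
\end{equation}
If $|w_0(0,0)|\geq c$, it follows that $w(t)$ has a uniformly bounded inverse in $X_r$ for small $r$ and $|t|$. This applies to $a$ and $\mu$. Consequently $P,V,\mu^{\pm1},G$ are uniformly bounded holomorphic functions of $t$ with values in $X_r$, for small $r$ and $|t|$.

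\section{The problem of stability near the boundary}

\subsection{Statement of the problem and strategy}

In this section we prove the following local theorem. It requires no analyticity away from the point $0\in\Gamma$.

\begin{thm}\label{Local}
Let $g_1,g_2$ satisfy $H(\rho,K)$, and let $h_1,h_2$ be their tangential parts in their respective boundary normal coordinates. There are $\rho',C,\theta>0$, depending only on $n,\rho,K,\chi$, such that for every $N\geq1$,
\[
\sup_{\D_{\rho'}}|h_1-h_2|\leq C\delta^\theta .
\]
\end{thm}

\noindent The proof has two steps. We first recover the series $P|_{t=0}$ from the measurements. This step is linear and takes the place of the moment problem in \cite{DKN1}. We then recover the metric from these series by means of (\ref{eik}) and (\ref{ricc}). We may assume that $\delta$ is small. Superscripts $1,2$ on the amplitudes refer to the two metrics.

\subsection{From the measurements to the amplitudes}

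\begin{lemma}\label{quasi}
There are $\rho_3,C_0>0$ with the following property. For every $R\geq C_0$ there is $C_R$ such that, if $m\geq1$, $Rm\leq\tau\leq2Rm$ and $\omega\in C_c^\infty(\{|y|<\rho_3\})$, then
\[
\Big|\langle\Lambda_gf_{\xi,\tau},\omega\rangle+\tau\int e^{\tau\varphi_\xi}\sum_{j\leq m}P_j(0,y)\,\tau^{-j}\,\omega\,dy\Big|\leq C_R\Big(\frac{C_0}{R}\Big)^m\|\omega\| .
\]
\end{lemma}

\begin{proof}
Let $\zeta(t,y)$ be a fixed cut-off function supported in $\D_{\rho_1/2}$ and equal to $1$ for $|t|,|y|\leq\rho_3$. Set
\[
v=\zeta\,e^{\tau\psi}\sum_{j<m}a_j\tau^{-j}.
\]
For $C_0$ large, the sum and its first derivatives are uniformly bounded on $\supp\zeta$. By (\ref{transport}),
\[
\Delta_g\Big(e^{\tau\psi}\sum_{j<m}a_j\tau^{-j}\Big)=e^{\tau\psi}\,\tau^{1-m}\,\Delta_ga_{m-1},
\]
which is bounded by $C(C/R)^{m-1}$ on $M\cap\supp\zeta$. On $M\cap\supp d\zeta$ we have $\mathrm{Re}\,\psi\leq-c$, and $\mathrm{Re}\,\varphi_\xi\leq-c$ on $\supp(\chi-\zeta(0,\cdot))$. Moreover $\tau e^{-c\tau}\leq Ce^{-cRm/2}\leq C(2/cR)^m$. Therefore, for a suitable $C_0$,
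\begin{equation}\label{resid}
\|\Delta_gv\|_{L^2}+\big\|v|_{t=0}-f_{\xi,\tau}\big\|\leq C_R(C_0/R)^m .
\end{equation}
Since $u_g^\omega$ is harmonic, Green's formula gives
\[
\langle\Lambda_g(v|_{t=0}),\omega\rangle=\int_M\langle dv,du_g^\omega\rangle_g\,dV_g=-\int_{t=0}\mu\,\partial_tv\;\omega\,dy-\int_M(\Delta_gv)\,u_g^\omega\,dV_g .
\]
By (\ref{PVbdry}), $\mu\,\partial_tv=\tau e^{\tau\varphi_\xi}\sum_{j\leq m}P_j\tau^{-j}$ on $\supp\omega$. Integration in $t$ and condition (a) give
\[
\|u_g^\omega\|_{L^2(\supp\zeta)}\leq C\big(\|\omega\|_{L^2}+\|du_g^\omega\|_{L^2}\big)\leq C\|\omega\| .
\]
The lemma now follows from (\ref{resid}) and (a).
\end{proof}

\begin{prop}\label{amp}
There are $r_1,C,\theta>0$ such that $\big\|(P^1-P^2)|_{t=0}\big\|_{r_1}\leq C\delta^\theta$ for every $\xi\in\Xi$.
\end{prop}

\begin{proof}
Let $D_j=(P_j^1-P_j^2)|_{t=0}$. By (\ref{PVbdry}), we have $|D_j|\leq C^{j+1}j!$ on a fixed polydisc. Let $R$ be a large integer, to be chosen, and let $E=\{|y|<R^{-1/2}\}$. Let $m\geq1$ satisfy $2Rm\leq N$, and set $\tau_l=R(m+l)$ for $0\leq l\leq m$.

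For $\omega\in C_c^\infty(E)$ we have $\|e^{-\tau_l\varphi_\xi}\omega\|\leq C\tau_l\,e^m\|\omega\|_{H^1}$. We apply Lemma \ref{quasi} to both metrics, with the test function $e^{-\tau_l\varphi_\xi}\omega$, and subtract. This gives
\begin{equation}\label{values}
\Big\|\sum_{j\leq m}D_j\tau_l^{-j}\Big\|_{H^{-1}(E)}\leq C_R\,e^m\big(\delta+(C_0/R)^m\big),\qquad0\leq l\leq m .
\end{equation}
The sum is the value of the polynomial $\sum_{j\leq m}D_j(Rm)^{-j}x^j$ at $x_l=m/(m+l)$. These nodes lie in $[1/2,1]$ and satisfy $|x_l-x_i|\geq|l-i|/(4m)$. So the coefficients of the $l$-th Lagrange basis polynomial are at most $2^m(4m)^m/(l!\,(m-l)!)$ in absolute value. The sum of these bounds over $l$ is $(16m)^m/m!\leq(16e)^m$. Hence
\[
(Rm)^{-j}\|D_j\|_{H^{-1}(E)}\leq C_R\,(16e^2)^m\big(\delta+(C_0/R)^m\big),\qquad j\leq m .
\]
We now fix $R\geq\max(16e^4C_0,\rho_3^{-2})$. We then take $m=\lfloor c\log(1/\delta)\rfloor$, with $c$ so small that $2Rc\leq1$ and $(16e^4)^m\delta\leq1$. Since $\log(1/\delta)\leq N$, the condition $2Rm\leq N$ holds. Using $m^j\leq j!\,e^m$, we get
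\[
\|D_j\|_{H^{-1}(E)}\leq C(Rm)^je^{-2m}\leq CR^jj!\,e^{-m},\qquad j\leq m .
\]
For $j>m$, the a priori bound gives $|D_j|\leq C(eC)^jj!\,e^{-m}$. Thus $\|D_j\|_{H^{-1}(E)}\leq C^{j+1}j!\,e^{-m}$ for all $j$.

Lemma \ref{twoconst}, applied to $D_j/(C^{j+1}j!)$, shows that $|D_j|\leq C^{j+1}j!\,\delta^\theta$ on a fixed polydisc, with $C$ and $\theta$ independent of $j$. The claim follows by summing the series which defines $\|\cdot\|_{r_1}$, for $r_1$ small.
\end{proof}

\subsection{Layer stripping and the proof of Theorem \ref{Local}}

We use the following form of Ovsyannikov's argument. Norms of vectors and matrices are the sums of the norms of their entries.

\begin{lemma}\label{Ovs}
Let $W\in C^1([0,t_0],X_{r_0}^k)$ and $0<\eta\leq1$. Suppose that $\|W(t)\|_{r_0}\leq A$, that $\|W(0)\|_{r_0}\leq\eta$, and that
\[
\|\partial_tW(t)\|_{r'}\leq\frac{A}{r-r'}\big(\|W(t)\|_r+\eta\big),\qquad0<r'<r\leq r_0 .
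\]
Then $\|W(t)\|_{r_0/2}\leq C(A)\,\eta^{1/2}$ for $0\leq t\leq\min\big(t_0,\,r_0/(2e^2A)\big)$.
\end{lemma}

\begin{proof}
The functions $w_r(t)=\|W(t)\|_r+\eta$ satisfy $w_{r'}(t)\leq2\eta+A(r-r')^{-1}\int_0^tw_r$. We iterate this $m$ times with steps $r-r'=r_0/(2m)$. With $\lambda=2At/r_0\leq e^{-2}$, we find
\[
w_{r_0/2}(t)\leq2\eta\,e^{\lambda m}+(A+1)\frac{(\lambda m)^m}{m!}\leq2\eta\,e^m+(A+1)e^{-m}.
\]
It remains to take $m=1+\lfloor\frac12\log(1/\eta)\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Local}]
Let $W(t)$ be the vector formed by the differences $P^1-P^2$ and $V^1-V^2$ for all $\xi\in\Xi$. We work with $0<r\leq r_0$ and $0\leq t\leq t_0$, where $r_0\leq r_1$ and $t_0$ are small. The key point is the estimate
\begin{equation}\label{closure}
\|G_1-G_2\|_r+\|\mu_1^{\pm1}-\mu_2^{\pm1}\|_r\leq C\|W(t)\|_r ,
\end{equation}
in which there is no loss in $r$.

To prove it, we subtract the identities (\ref{eik}) for the two metrics:
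\[
(G_1-G_2)(V_0^1,V_0^1)=(P_0^2)^2-(P_0^1)^2+G_2(V_0^2,V_0^2)-G_2(V_0^1,V_0^1).
\]
The norm of the right-hand side is at most $C\|W\|_r$. By (\ref{nearconst}), $\|V_0^1-i\xi\|_r\leq C(r_0+t_0)$. Hence
\[
\|(G_1-G_2)(\xi,\xi)\|_r\leq C\|W\|_r+C(r_0+t_0)\|G_1-G_2\|_r,\qquad\xi\in\Xi .
\]
By polarization, the entries of a symmetric matrix are fixed linear combinations of the values of its quadratic form on $\Xi$. For $r_0+t_0$ small the last term can therefore be absorbed, and we obtain the bound on $G_1-G_2$. Next, by (\ref{muG}),
\[
(\mu_1-\mu_2)\sum_{i=0}^{2n-5}\mu_1^i\,\mu_2^{2n-5-i}=\det G_1-\det G_2 .
\]
Since $n\geq3$, the sum is not empty, and its value at the origin is at least $c$. By (\ref{nearconst}) it has a bounded inverse in $X_r$. This bounds $\mu_1-\mu_2$, and then $\mu_1^{-1}-\mu_2^{-1}$, which proves (\ref{closure}).

We now subtract the systems (\ref{ricc}) for the two metrics. Each term contains exactly one of the operators $\partial_{y_a}$, $S$, and all the factors are bounded in $X_{r_0}$. So (\ref{scale}) and (\ref{closure}) give
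\[
\|\partial_tW\|_{r'}\leq\frac{C}{r-r'}\,\|W\|_r,\qquad 0<r'<r\leq r_0 .
\]
By (\ref{PVbdry}) and Proposition \ref{amp}, $\|W(0)\|_{r_0}\leq C\delta^\theta$. Lemma \ref{Ovs} yields $\|W(t)\|_{r_0/2}\leq C\delta^{\theta/2}$ on a fixed interval $[0,t_1]$. By (\ref{closure}) and $h^{-1}=\mu^{-2}G$, we get $|h_1-h_2|\leq C\delta^{\theta/2}$ on $[0,t_1]\times(-r_0/2,r_0/2)^d$. Lemma \ref{twoconst} extends this to a polydisc, with a smaller exponent.
\end{proof}

\noindent The same argument controls the harmonic functions with boundary values in $\mathcal B$.

\begin{lemma}\label{harm}
Let $g_j\in\K_j$ and $f\in\mathcal B$, and let $u_j(t,y)$ be the expression of $u_{g_j}^f$ in the boundary normal coordinates of $g_j$. Then $|u_1-u_2|\leq C\delta^\theta$ on a fixed polydisc centered at $0$.
\end{lemma}

\begin{proof}
Since $0\notin\supp f$, the $u_j$ are holomorphic and bounded on a fixed polydisc by Lemma \ref{MNlemma}, and they vanish for $t=0$. By (\ref{lapl}), the functions $p_j=\mu_j\partial_tu_j$ and $v_j=\nabla u_j$ satisfy
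\[
\partial_tp_j=-\dv(\mu_j^{-1}G_jv_j),\qquad\partial_tv_j=\nabla(\mu_j^{-1}p_j),
\]
with $p_j=-\Lambda_{g_j}f$ and $v_j=0$ at $t=0$. By (\ref{defdelta}), Lemma \ref{twoconst} and Theorem \ref{Local}, the vector $W=(p_1-p_2,v_1-v_2)$ satisfies the hypotheses of Lemma \ref{Ovs} with $\eta=C\delta^\theta$. So $W=O(\delta^{\theta/2})$ on a fixed real half-neighbourhood of $0$. We integrate $\partial_tu_j=p_j/\mu_j$ in $t$ and apply Lemma \ref{twoconst}.
\end{proof}

\section{From the boundary patch to the whole manifold}

We write $u_j^f=u_{g_j}^f$. By the maximum principle and Hopf's lemma, for $b\in\{b_0,b_1\}$ the function $u_g^b$ is positive in $M^\circ$, and its normal derivative does not vanish on $\partial M\setminus\supp b$. In particular the map
\[
U_g=\big(u_g^{b_0},\,u_g^{y_1b_1},\dots,u_g^{y_db_1}\big):M\to\R^n
\]
has an invertible differential at $y_*$, and is injective near $y_*$. By analyticity, $dU_g$ is invertible on a dense open subset of $M^\circ$.

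\subsection{Uniqueness}

We need a version of the theorem of \cite{LaU} which uses only our voltages.

\begin{prop}\label{uniq}
Let $g_j$ be an analytic metric on $M_j$. If $\e_N=0$ for all $N$, then there is an analytic diffeomorphism $\Phi_0:M_1\to M_2$ with $\Phi_0^*g_2=g_1$ and $\Phi_0|_\Gamma=\id$.
\end{prop}

\begin{proof}
Call a germ $F$ of an analytic isometry from $M_1^\circ$ to $M_2^\circ$ \emph{admissible} if $u_2^f\circ F=u_1^f$ for all $f\in\mathcal B$. Letting $N\to\infty$ in Theorem \ref{Local} and Lemma \ref{harm}, we see that the map which identifies the two systems of boundary normal coordinates is admissible at the interior points near $0$.

\emph{An admissible germ can be continued along every smooth path $\gamma$ in $M_1^\circ$.} Suppose that it has been continued along $\gamma|_{[0,s)}$. The image curve has the same speed as $\gamma$, so it converges to a point $q\in M_2$. At $q$ both $u_2^{b_0}$ and $u_2^{b_1}$ are positive, because their values are those of $u_1^{b_0}$ and $u_1^{b_1}$ at $\gamma(s)$. Since $b_0b_1=0$, the point $q$ is interior. For $p=\gamma(s')$ with $s'$ close to $s$, the map $\exp_{F(p)}\circ\,dF_p\circ\exp_p^{-1}$ continues $F$ analytically to a ball containing $\gamma(s)$. The identities which define admissibility persist by analyticity.

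\emph{There is at most one admissible germ at each point.} Let $F,F'$ be two of them at $x$. Continue both along a path of finite length from $x$ to $y_*$ which lies in $M_1^\circ$ except for its end point. Each image curve converges to a point $q\in M_2$ at which $u_2^f(q)=f(y_*)$ for all $f\in\mathcal B$. Taking $f=b_0$ shows that $q\in\partial M_2$, and the other functions of $\mathcal B$ then show that $q=y_*$. Near the end of the path, both germs thus take values in a set on which $U_{g_2}$ is injective. As $U_{g_2}\circ F=U_{g_2}\circ F'$, they coincide there, and hence at $x$.

The admissible germs therefore define a local isometry $\Phi_0:M_1^\circ\to M_2^\circ$. Exchanging the two manifolds gives a map in the other direction. Both compositions are admissible maps of a manifold to itself, so they are the identity. Thus $\Phi_0$ is an isometry of the interiors, and it preserves the distance to the boundary. In the normal collars it has the form $(t,z)\mapsto(t,\beta(z))$, where $\beta$ is an analytic diffeomorphism of the boundaries. So $\Phi_0$ extends analytically to $M_1$. Finally, $\beta$ is the identity near $0$, and hence on $\Gamma$.
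\end{proof}

\subsection{Approximate isometries}

\begin{prop}\label{near}
Let $\K$ be an analytically bounded set of metrics on $M$, let $g_0\in\K$, and let $\Sigma$ be the component of $\partial M$ containing $\Gamma$. There are a $C^0$ neighbourhood $\mathcal N$ of $g_0$ in $\K$ and constants $\theta,C_k$ with the following property. For all $g_1,g_2\in\mathcal N$ there is a diffeomorphism $\Phi$ of $M$, equal to the identity on $\Sigma$, which satisfies (\ref{mainest}) for every $N$.
\end{prop}

\begin{proof}
After shrinking $\hat M$, we may assume that all the metrics of $\K$ are defined on it. We consider families of functions, tensors or maps indexed by $(g_1,g_2)\in\mathcal N^2$. The neighbourhood $\mathcal N$ will be shrunk finitely many times.

A family $w$ is \emph{regular at $x$} if, for $\mathcal N$ small enough, it extends holomorphically with a uniform bound to a fixed complex neighbourhood of $x$. It is \emph{small at $x$} if, for $\mathcal N$ small enough and some $C,\theta>0$, we have $|w|\leq C\delta^\theta$ on a fixed real neighbourhood of $x$, for every $N$. Differences of maps are taken in a chart. Lemma \ref{twoconst} shows that, for a regular family, the set of points at which it is small is both open and closed. Together with Cauchy's inequalities, this gives the following principle.

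\begin{quote}
(P) If a family is regular at every point of a connected open subset of $\hat M$, or of $\partial M$, and is small at one point of this set, then it is small at all of its points. On each compact subset, all its derivatives are $O(\delta^\theta)$ with a common exponent $\theta$.
\end{quote}

An \emph{approximate isometry} on an open set $O\subset\hat M$ is a family of maps $F:O\to\hat M$ with the following properties.
\begin{itemize}
\item[1)] At each point of $O$, it is regular and tends to the identity on a complex neighbourhood as $g_1,g_2\to g_0$.
\item[2)] $F^*g_2-g_1$ is small at each point of $O$.
\item[3)] For $f\in\mathcal B$, $u_2^f\circ F-u_1^f$ is small at each point of $O\cap M^\circ$.
\end{itemize}
By 1) and Lemma \ref{MNlemma}, the families in 2) and 3) are regular at the points in question.

\vskip .05in
\noindent\emph{Step 1: the starting point.} Let $\kappa_j(t,y)$ be the boundary normal parametrization for $g_j$. By Theorem \ref{Local} and Lemma \ref{harm}, $F_0=\kappa_2\circ\kappa_1^{-1}$ is an approximate isometry on a neighbourhood $O_0$ of $0\in\Gamma$. It is the identity on $O_0\cap\partial M$.

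\vskip .05in
\noindent\emph{Step 2: continuation.} Choose $r>0$ such that, for every $p\in M$, the $g_0$-ball $B(p,3r)\subset\hat M$ is a normal ball. Let $F$ be an approximate isometry near $p\in M^\circ$, and define
\[
\tilde F=\exp^{g_2}_{F(p)}\circ\,dF_p\circ(\exp_p^{g_1})^{-1}.
\]
The geodesic flow is holomorphic and depends continuously on the metric, so $\tilde F$ has property 1) on $B(p,2r)$. Since $F$ maps geodesics of $F^*g_2$ to geodesics of $g_2$, on a fixed neighbourhood of $p$ we have
\[
F=\exp^{g_2}_{F(p)}\circ\,dF_p\circ(\exp_p^{F^*g_2})^{-1}.
\]
The metrics $F^*g_2$ and $g_1$ differ by $O(\delta^\theta)$ in $C^2$ near $p$. Gronwall's inequality for the geodesic equation then shows that $\tilde F-F$ is small at $p$. By (P), so are its derivatives, and therefore $\tilde F$ satisfies 2) and 3) at $p$. By (P) again, $\tilde F$ is an approximate isometry on every open set $O$ such that $p\in O\subset B(p,2r)$ and both $O$ and $O\cap M^\circ$ are connected.

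Cover $M$ by finitely many coordinate balls $O_1,\dots,O_L$ of diameter less than $r$, each meeting $M$ in a ball or a half-ball. As $M^\circ$ is connected, we can number them so that $O_i\cap M^\circ$ meets $O_0\cup\dots\cup O_{i-1}$. By induction we obtain an approximate isometry $F_i$ on each $O_i$.

\vskip .05in
\noindent\emph{Step 3: the maps agree on overlaps.} Every component of $O_i\cap O_j$ which meets $M$ contains a point $x\in M^\circ$ at which $dU_{g_0}$ is invertible. For $g_2$ near $g_0$, the map $U_{g_2}$ is uniformly bi-Lipschitz on a fixed neighbourhood of $x$. By 3), $U_{g_2}\circ F_i-U_{g_2}\circ F_j$ is small at $x$, and hence so is $F_i-F_j$. By (P), $F_i-F_j$ is small at every point of $O_i\cap O_j\cap M$.

\vskip .05in
\noindent\emph{Step 4: the maps almost preserve the boundary.} Let $s$ be the signed $g_0$-distance to $\partial M$, and let $x\in O_i\cap\partial M$. Choose $b\in\{b_0,b_1\}$ with $x\notin\supp b$. By Lemma \ref{MNlemma}, $u_2^b\circ F_i-u_1^b$ is regular at $x$. It is small at the nearby interior points, so it is small at $x$. Near $x$, both $u_1^b$ and $u_2^b$ vanish on $\partial M$. By Hopf's lemma for $g_0$ and continuity, $|u_2^b|\geq c|s|$ on a fixed neighbourhood of $x$ in $\hat M$. It follows that the restriction of $s\circ F_i$ to $\partial M$ is small at $x$.

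Next, consider the set of $x\in\Sigma$ at which the restriction of $F_i-\id$ to $\partial M$ is small. By Step 3, this condition does not depend on the index $i$ for which $x\in O_i$. The set contains $0$ by Step 1, and it is open and closed by (P). So it is all of $\Sigma$.

\vskip .05in
\noindent\emph{Step 5: gluing.} Fix a smooth auxiliary metric on $\hat M$ which is a product $ds^2+h_\flat$ in a collar of $\partial M$, and let $\mathrm{Exp}$ be its exponential map. Let $(\vartheta_i)$ be a partition of unity on $M$ with $\supp\vartheta_i$ compact in $O_i$. Near $\supp\vartheta_i$, write $F_i(x)=\mathrm{Exp}_xZ_i(x)$, and set $Z=\sum_i\vartheta_iZ_i$.

Let $Y$ be the vector field along $\partial M$ which equals $Z$ on $\Sigma$, and equals the normal component of $Z$ on $\partial M\setminus\Sigma$. Extend it to $M$ by using the product structure and a cut-off function of $s$. By Steps 3 and 4 and compactness, there is one exponent $\theta$ such that, in every $C^k$ norm,
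\[
Z-Z_i=O(\delta^\theta)\quad\text{on }\supp\vartheta_i,\qquad Y=O(\delta^\theta)\quad\text{on }M .
\]
Define $\Phi(x)=\mathrm{Exp}_x(Z-Y)(x)$. The field $Z-Y$ vanishes on $\Sigma$ and is tangent to $\partial M$, which is totally geodesic for the auxiliary metric. So $\Phi$ fixes $\Sigma$ pointwise and maps $\partial M$ into itself. By 1), $\Phi$ is $C^1$-close to the identity when $\mathcal N$ is small. It is therefore a diffeomorphism of $M$. On $\supp\vartheta_i$,
\[
\Phi^*g_2-g_1=(\Phi^*g_2-F_i^*g_2)+(F_i^*g_2-g_1),
\]
and both terms are $O(\delta^\theta)$ in every $C^k$ norm.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

Replacing $\K_1$ and $\K_2$ by their closures, we may assume that they are compact in $C^0$. Each $\e_N$ is a continuous function on $\K_1\times\K_2$, and $\e_N$ is non-decreasing in $N$. Let $\mathcal Z$ be the compact set on which all the $\e_N$ vanish.

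Let $(g_1^0,g_2^0)\in\mathcal Z$, and let $\Phi_0$ be given by Proposition \ref{uniq}. The set $\K_1\cup\Phi_0^*\K_2$ is analytically bounded on $M_1$, and $\Lambda_{\Phi_0^*g_2}=\Lambda_{g_2}$ for all $g_2$. We apply Proposition \ref{near} to this set, with $g_0=g_1^0$, and compose the resulting diffeomorphism with $\Phi_0$. This proves (\ref{mainest}) for all pairs in a neighbourhood of $(g_1^0,g_2^0)$. If $M_1=M_2$ with the same patch, then $\Phi_0$ is the identity on $\Sigma$ by analyticity, and so is the composition.

Finitely many of these neighbourhoods cover $\mathcal Z$, and we take the smallest of the exponents. The complement of their union is compact, and at each of its points some $\e_N$ is positive. Hence there are $N_0$ and $c>0$ such that $\e_{N_0}\geq c$ on this complement. There we have $\delta\geq\min(c,e^{-N_0})$ for every $N$. It suffices to take $\delta_0$ smaller than this number. \qed

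\subsection{Proof of Corollary \ref{Coro}}

Let $\e=\|\Lambda_{g_1}-\Lambda_{g_2}\|_\Gamma$. If $\e=0$, we apply Proposition \ref{uniq}. Otherwise we take $N=\lceil\log(1/\e)\rceil$. Since $\|f_{\xi,\tau}\|\leq C\tau$, we have $\delta\leq CN\e+\e\leq C\e^{1/2}$, and Theorem \ref{Main} applies when $\e$ is small. \qed

\section{A few examples: the limits of H\"older stability}

Theorem \ref{Sharp} is proved by a dimension count, in the spirit of \cite{Ma,KRS}. We use polynomial metrics on $\B$. For a real polynomial $w$, put $v=|x|^2w$ and
\[
g_v=g_e+w(x)\big(|x|^2g_e-(x\cdot dx)^2\big)=dr^2+r^2(1+v)\,d\Omega^2 ,
\]
where $r=|x|$ and $d\Omega^2$ is the round metric. Write $\Lambda_v$ for the full DN map of $g_v$. Let $\Pi_J$ be the orthogonal projection onto the spherical harmonics of degree at most $J$.

\subsection{Two estimates}

\begin{lemma}\label{ex}
Suppose that $|v|\leq1/2$ and $|\nabla v|\leq1$ on $\B$. There are $c,C>0$, depending only on $n$, such that for all $J$ and all $r_0\in(0,1)$,
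\begin{gather}
\mathbf d(g_{-v},g_v)\geq c\,\sup_\B|v|^4,\label{lower}\\
\|(1-\Pi_J)(\Lambda_v-\Lambda_{-v})\|_{H^{1/2}\to H^{-1/2}}\leq C\Big(\sup_{r_0\leq|x|\leq1}|v|+r_0^J\Big).\label{upper}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Phi$ be a diffeomorphism of $\B$ which fixes $\partial\B$, and let $\lambda=\|\Phi^*g_v-g_{-v}\|_{C^0}$. We may assume that $\lambda$ is small and positive. Then $\Phi$ is $(1+C\lambda)$-bi-Lipschitz from $g_{-v}$ to $g_v$. For both metrics the distance to the boundary is $1-|x|$. So if $x=r\omega$ and $\Phi(x)=r'\omega'$, with $\omega,\omega'\in\partial\B$, then $|r-r'|\leq C\lambda$.

The image of the radial segment from $x$ to $\omega$ joins $r'\omega'$ to $\omega$, and its length is at most $1-r'+C\lambda$. If $r\geq\sqrt\lambda$, this curve stays in $\{|x|\geq r/2\}$. Its length is then at least $\big((1-r')^2+r^2|\omega-\omega'|^2/8\big)^{1/2}$, so that $r|\omega-\omega'|\leq C\sqrt\lambda$. Hence $|\Phi(x)-x|\leq C\sqrt\lambda$. This also holds, trivially, when $r<\sqrt\lambda$.

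Let $B'\subset\B$ be a Euclidean ball of radius $\lambda^{1/4}$. The symmetric difference of $B'$ and $\Phi(B')$ has volume at most $C\lambda^{1/4}|B'|$. The $g_{-v}$-volume of $B'$ equals the $g_v$-volume of $\Phi(B')$ up to a factor $1+O(\lambda)$. So the mean value of $(1+v)^{d/2}-(1-v)^{d/2}$ over $B'$ is $O(\lambda^{1/4})$. As $v$ is Lipschitz, we get $\sup|v|\leq C\lambda^{1/4}$, which proves (\ref{lower}).

For (\ref{upper}), let $\gamma_v=\sqrt{\det g_v}\,g_v^{-1}$, so that $|\gamma_v-I|\leq C|v|$. Alessandrini's identity reads
\[
\langle(\Lambda_v-\Lambda_0)f,\omega\rangle=\int_\B(\gamma_v-I)\nabla u_{g_v}^f\cdot\nabla u_{g_e}^\omega\,dx ,
\]
where $\nabla$ is now the full Euclidean gradient. If $\Pi_J\omega=0$, the expansion in harmonic polynomials gives
\[
\|\nabla u^\omega_{g_e}\|_{L^2(|x|<r_0)}\leq r_0^J\,\|\nabla u^\omega_{g_e}\|_{L^2(\B)} .
\]
We split the integral at $|x|=r_0$, and argue in the same way for $-v$.
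\end{proof}

\subsection{Proof of Theorem \ref{Sharp}, parts i) and ii)}

Let $D$ be a large integer, $J=\lfloor D/10\rfloor$ and $s=x\cdot x$. Consider the space of radial polynomials
\[
v=s(1-s)^Dp(s),\qquad\deg p\leq J+1,
\]
which has dimension $J+2$. Let $\mathcal S$ be the sphere $\{\sup_\B|v|=\eta\}$ in this space.

For $v\in\mathcal S$, Markov's inequality gives $|w|=|v/s|\leq CD^2\eta$ for $s\in[0,1]$. On the complex $\rho$-neighbourhood of $\B$, the variable $s$ stays within distance $3\rho$ of $[0,1]$. Bernstein's inequality then gives $|w|\leq CD^2\eta\,e^{C_1\sqrt\rho\,D}$ there. We choose
\[
\eta=e^{-2C_1\sqrt\rho\,D}.
\]
Then $g_{\pm v}\to g_e$ uniformly on this neighbourhood as $D\to\infty$. In particular, for large $D$, we have $g_{\pm v}\in\mathcal A_\rho$ and Lemma \ref{ex} applies.

The operators $\Lambda_{\pm v}$ act as scalars $\sigma_l(\pm v)$ on the spherical harmonics of degree $l$. The map $v\mapsto(\sigma_l(v)-\sigma_l(-v))_{0\leq l\leq J}$ is odd and continuous from $\mathcal S$ to $\R^{J+1}$. By the Borsuk-Ulam theorem it vanishes at some $v$. For this $v$ we have $\Pi_J(\Lambda_v-\Lambda_{-v})=0$.

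On $[0,1/4]$ we have $|s\,p(s)|\leq(4/3)^D$. Chebyshev's inequality for the growth of polynomials gives $|s\,p(s)|\leq14^{J+2}(4/3)^D$ on $[0,1]$. Hence $|v|\leq14^{J+2}(2/3)^D\leq Ce^{-D/10}$ for $1/2\leq s\leq1$. Lemma \ref{ex} with $r_0=2^{-1/2}$ now yields
\[
\|\Lambda_v-\Lambda_{-v}\|_{H^{1/2}\to H^{-1/2}}\leq Ce^{-D/30},\qquad\mathbf d(g_{-v},g_v)\geq c\,e^{-8C_1\sqrt\rho\,D}.
\]
Letting $D\to\infty$, we see that $\theta$-stability forces $\theta\leq240\,C_1\sqrt\rho$. This proves i).

For ii), fix any $\rho$. By Cauchy's inequalities, the same metrics satisfy
\[
|\partial^\alpha(g_{\pm v}-g_e)|\leq o(1)\,\alpha!\,(n/\rho)^{|\alpha|}\quad\text{on }\B\quad\text{as }D\to\infty,
\]
uniformly in $\alpha$. Since $\inf_kL_k(\rho/n)^k>0$, they belong to the class in ii) when $D$ is large. So $\theta$-stability of this class would give $\theta\leq240\,C_1\sqrt\rho$ for every $\rho$, which is impossible. \qed

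\subsection{Proof of Theorem \ref{Sharp}, part iii)}

We now use the space of polynomials
\[
v=|x|^2w,\qquad w=(1-|x|^2)^Dp(x),\qquad\deg p\leq D,
\]
whose dimension is at least $D^n/n!$. Let $\mathcal S$ again be the sphere $\{\sup_\B|v|=\eta\}$.

For $v\in\mathcal S$ we have $|p|\leq16(4/3)^D\eta$ on a fixed cube contained in $\{1/4\leq|x|\leq1/2\}$. By Chebyshev's inequality in each variable, there is $A=A(n)\geq1$ such that $|p|,|w|\leq A^D\eta$ on the complex $1$-neighbourhood of $\B$. We choose $\eta=(2A)^{-D}$. For large $D$, we then have $g_{\pm v}\in\mathcal A_\rho$, Lemma \ref{ex} applies, and $|v|\leq(1-|x|)^D$ on $\B$.

Let $\ell=8\log(2A)/\theta$, $r_0=1-e^{-\ell}$ and $J=\lceil\ell e^\ell D\rceil$. The right-hand side of (\ref{upper}) is at most $C_2e^{-\ell D}$. The range of $\Pi_J$ has dimension at most $C_\ell D^{n-1}$. If $m<D/(n!\,C_\ell)$, the Borsuk-Ulam theorem provides $v\in\mathcal S$ such that $\Pi_J(\Lambda_v-\Lambda_{-v})f_i=0$ for $i=1,\dots,m$. For this $v$,
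\[
\max_i\|(\Lambda_v-\Lambda_{-v})f_i\|_{H^{-1/2}}\leq C_2e^{-\ell D},\qquad\mathbf d(g_{-v},g_v)\geq c\,(2A)^{-4D}=c\,e^{-\theta\ell D/2}.
\]
We take $D=\lceil\ell^{-1}\log(C_2/\e)\rceil$. The first quantity is then at most $\e$. The second is at least $c'\e^{\theta/2}$, which exceeds $\e^\theta$ for small $\e$. The condition on $m$ holds when $m\leq c\log(1/\e)$ with $c$ small enough. \qed

\end{document}
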